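# Realizability of sieve data and the limits of sieves of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The data of a sieve problem are correlation functions of a lattice gas on the primes, truncated by size rather than by order. We construct processes which realize these data and behave as badly as possible. It follows that the sifting limit in dimension $\kappa$ is $2\kappa+O(\kappa^{1/3})$. The upper bound is Selberg's; the best earlier lower bound known to us is $(2/e+o(1))\kappa$. We also show that no upper bound sieve improves Selberg's constant $2^kk!$ for prime $k$-tuples by more than a factor $(1+o(1))\sqrt{2\pi k}$. Finally, no nonnegative sieve weight, whether or not it is a square, detects more than $O(\log k)$ primes in a $k$-tuple. This is the order attained by Maynard and Tao.

## 1. Introduction

A *sieve problem* asks what proportion of a sequence can avoid all the primes up to $z$, given only the proportion $g(d)$ divisible by each $d$ up to a *level* $D$; for an overview see [6, 8]. The primes dividing a random member of the sequence form a point process. The numbers $g(d)$ are some of its correlation functions, and the quantity sought is the probability of the empty configuration. When $g(p)$ averages $\kappa/p$ the problem has *dimension* $\kappa$. The *sifting limit* $\beta_\kappa$ is the exponent beyond which the level $D=z^s$ forces this probability to be positive.

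In this form the sieve is a truncated moment problem of the kind studied by Kuna, Lebowitz and Speer [10]. They regard prescribed correlations as a linear functional on polynomials in the configuration. If the functional is positive on a given set of configurations, the Riesz–Krein theorem extends it to a process carried by that set. For the sieve, the polynomials are the sieve weights and the criterion is a duality already used by Selberg [14].

The obstacle to using such a criterion, noted in [10], is that the nonnegative polynomials are hard to describe. In this paper we bound all of them at once. We pair a polynomial with a family of densities that depends analytically on a complex parameter. The level controls the growth of the pairing, and the maximum principle then applies.

Definitions are collected in Section 2. In Section 3 we recall the realizability criterion and prove a lower bound for the $L^1$ norm of an arbitrary polynomial of level $D$. Section 4 treats sieves of dimension $\kappa$ and contains the main result, Theorem 4.3:
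$$\beta_\kappa=2\kappa+O(\kappa^{1/3}).$$
In Section 5 we apply the method to weights for prime tuples.

We now describe earlier work. It is known that $\beta_{1/2}=1$ and $\beta_1=2$, and no value with $\kappa>1$ is known. For large $\kappa$ the Rosser–Iwaniec sieve [9] gives the upper bound $(3.59\ldots+o(1))\kappa$. The sieves of Ankeny and Onishi [1] and of Diamond, Halberstam and Richert [3] give $(2.44\ldots+o(1))\kappa$. Selberg [14] proved that
$$\beta_\kappa\le 2\kappa+\tfrac{19}{36}+o(1)\qquad(\kappa\to\infty);\tag{1.1}$$
see also [5]. The question is whether the coefficient $2$ is best possible.

To study it, Selberg introduced a model in which all sifting primes have the same size, and deduced $\beta_\kappa\ge(1/e+o(1))\kappa$. Brady [2] showed that Selberg's sieve is asymptotically optimal in this model, and obtained $\beta_\kappa\ge(2/e+o(1))\kappa$. The same model arises in the study of $k$-wise independent bits [12]. Passing to the model is what costs the factor $e$, and our argument treats primes of all sizes together.

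For prime tuples, Maynard [11] and, independently, Tao found weights that detect $\gg\log k$ primes among $k$ shifts. The Polymath project [13] showed that this order cannot be exceeded by the squares of divisor sums which they use. We prove the same for every nonnegative weight.

Bounding a polynomial through analytic continuation goes back to Bernstein; for related arguments on the discrete cube see [4]. The processes of Section 4.2 are relatives of Selberg's parity examples [14].

## 2. Definitions

Let $X$ be a finite set of *sites*. Each site $\alpha$ has a *norm* $N(\alpha)>1$, a *density* $g(\alpha)\in[0,1)$ and *odds* $r(\alpha)=g(\alpha)/(1-g(\alpha))$. We extend $N$, $g$ and $r$ multiplicatively to subsets of $X$.

A *configuration* $\eta\in\{0,1\}^X$ is identified with its set of occupied sites, and $\eta_A=\prod_{\alpha\in A}\eta_\alpha$. The symbols $\mathbb P$ and $\mathbb E$ refer to the product measure with $\mathbb E\eta_\alpha=g(\alpha)$. We put
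$$V=\mathbb P(\emptyset)=\prod_{\alpha\in X}(1-g(\alpha)).$$

For $D\ge1$, a *polynomial of level $D$* is a function
$$\theta(\eta)=\sum_{N(A)\le D}\lambda_A\eta_A,\qquad \lambda_A\in\mathbb R .$$
Its *main term* is $L(\theta)=\sum\lambda_Ag(A)=\mathbb E\theta$. We call $\theta$ a *lower bound sieve* if $\theta\le\mathbf 1_\emptyset$ everywhere, and an *upper bound sieve* if $\theta\ge\mathbf 1_\emptyset$ everywhere. No bound on the coefficients is imposed. The best main terms are
$$m_-=\sup_{\theta\le \mathbf 1_\emptyset}L(\theta),\qquad m_+=\inf_{\theta\ge\mathbf 1_\emptyset}L(\theta).$$
Note that $m_-\ge0$ and that $m_-$ is nondecreasing in $D$.

**Definition 2.1.** A probability measure $\mu$ on $\{0,1\}^X$ *realizes $g$ to level $D$* if $\int\eta_A\,d\mu=g(A)$ whenever $N(A)\le D$.

### 2.1. Sifting by primes

In the classical setting $X$ is the set of primes $p\le z$ and $N(p)=p$. A configuration is then a squarefree integer. A realization is a weighted sequence whose remainder terms vanish for all $d\le D$, and $\mu(\emptyset)$ is its unsifted proportion.

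A function $g$ on the primes, with values in $[0,1)$, has *dimension* $\kappa>0$ if
$$\sum_{p\le y}g(p)\log p=\kappa\log y+O(1).$$
In that case $g(p)\to0$. Writing $x_p=\log p/\log z$, we also have
$$\sum_{p\le z}g(p)\,x_pf(x_p)\longrightarrow\kappa\int_0^1f(x)\,dx\qquad(z\to\infty)\tag{2.1}$$
for every bounded, piecewise continuous $f$ on $[0,1]$.

**Definition 2.2.** The *sifting limit* $\beta_\kappa$ is the infimum of those $s$ such that, for every $g$ of dimension $\kappa$, one has $m_->0$ at level $D=z^s$ for all large $z$.

Our lower bounds for $\beta_\kappa$ hold for each individual $g$ of dimension $\kappa$. They therefore also apply when the dimension is defined by a one-sided inequality.

## 3. The realizability problem

### 3.1. Necessary and sufficient conditions

We use the Riesz–Krein theorem in the form of [10, Theorem 3.6]. Let $W_0\subset W$ be vector spaces of real functions such that each element of $W$ lies between two elements of $W_0$. Then every nonnegative linear functional on $W_0$ has a nonnegative linear extension to $W$.

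**Proposition 3.1.** *There is a realization $\mu$ of $g$ to level $D$ with $\mu(\emptyset)=c$ if and only if $m_-\le c\le m_+$.*

*Proof.* Necessity follows by integrating sieves against $\mu$. If $\mathbf 1_\emptyset$ has level $D$, then $m_-=m_+=V$ and we take $\mu=\mathbb P$. Otherwise put $L(\theta+b\mathbf 1_\emptyset)=L(\theta)+bc$. This functional is nonnegative on nonnegative functions: use $L=\mathbb E$ when $b=0$, $c\ge m_-$ when $b>0$, and $c\le m_+$ when $b<0$. Its domain contains the constants, so it extends nonnegatively to all functions on the finite set $\{0,1\}^X$. The extension is integration against the required $\mu$. ∎

### 3.2. A bound for all polynomials

**Theorem 3.2.** *Let $Y\subset X$ be a set of sites with $g(\alpha)\le1/2$. For every polynomial $\theta$ of level $D$ and every $\sigma>0$,*
$$\mathbb E|\theta|\ \ge\ |\theta(\emptyset)|\,V\,D^{-\sigma}\prod_{\alpha\in Y}\bigl(1-g(\alpha)+g(\alpha)N(\alpha)^{-2\sigma}\bigr)^{-1}.\tag{3.1}$$

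**Remark 3.3.** Suppose that $Y=X$. Selberg's upper bound sieve has main term
$$\Bigl(\sum_{N(A)\le\sqrt D}r(A)\Bigr)^{-1}=\frac{V}{\mathbb P(N(\eta)\le\sqrt D)},$$
and Rankin's inequality states that $\mathbb P(N(\eta)\le \sqrt D)\le D^{\sigma}\,\mathbb E N(\eta)^{-2\sigma}$. On the other hand, (3.1) gives
$$m_+\ge \frac{V}{D^{\sigma}\,\mathbb E N(\eta)^{-2\sigma}}.$$
So no upper bound sieve gains more over Selberg's than is lost in Rankin's inequality.

Let $\mathcal H$ be the algebra of bounded continuous functions on $\{\operatorname{Re}w\ge0\}$ which are analytic in the interior.

**Definition 3.4.** A family of functions $\Phi_w:\{0,1\}^X\to\mathbb C$, defined for $\operatorname{Re}w\ge0$, is *admissible* if

1. $|\Phi_{it}(\eta)|\le1$ for all real $t$ and all $\eta$;
2. for every $A\subset X$, the function $w\mapsto N(A)^{-w}\,\mathbb E[\eta_A\Phi_w]$ belongs to $\mathcal H$.

The following proposition underlies all our results.

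**Proposition 3.5.** (a) *A product of admissible families on disjoint sets of sites is admissible on their union.*

(b) *If $\Phi$ is admissible and $\theta$ has level $D$, then for $\sigma>0$,*
$$|\mathbb E[\theta\Phi_\sigma]|\le D^\sigma\sup_{t\in\mathbb R}|\mathbb E[\theta\Phi_{it}]|\le D^\sigma\,\mathbb E|\theta| .$$

(c) *Under the same hypotheses, for every $b>0$,*
$$\int_{\mathbb R}D^{-it}\,\mathbb E[\theta\Phi_{it}]\,\frac{dt}{(1+ibt)^2}=0 .$$

*Proof.* Part (a) follows from independence. For the other parts, observe that
$$f(w):=D^{-w}\,\mathbb E[\theta\Phi_w]=\sum_{N(A)\le D}\lambda_A\Bigl(\frac D{N(A)}\Bigr)^{-w}N(A)^{-w}\,\mathbb E[\eta_A\Phi_w]$$
belongs to $\mathcal H$. The Phragmén–Lindelöf principle gives $|f(\sigma)|\le\sup_t|f(it)|$, which is (b). Cauchy's theorem, applied to $f(w)(1+bw)^{-2}$ on large half discs in the right half plane, gives (c). ∎

On a single site the constant family $\Phi_w(\eta)=1-\eta$ is admissible. The next lemma supplies a better one.

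**Lemma 3.6.** *Consider one site, with norm $N$, density $g\le1/2$ and odds $r$. Let $\sigma\ge0$, and assume $g<1/2$ if $\sigma=0$. Put $a=N^{-\sigma}$ and $u=N^{-w}$. Then*
$$\Phi_w(0)=\frac{u+ra}{u(1+rau)},\qquad \Phi_w(1)=\frac{u-a}{u(1-au)}\tag{3.2}$$
*is an admissible family. When $\sigma=0$, the second expression is read as $-1/u$.*

*Proof.* Both expressions have modulus one when $|u|=1$. Since $ra<1$, the functions $u\Phi_w(0)$ and $u\Phi_w(1)$ are analytic in $u$ on the closed unit disc. Hence $N^{-w}\mathbb E[\eta\Phi_w]=g\,u\Phi_w(1)$ lies in $\mathcal H$.

The function $\mathbb E\Phi_w$ could have a simple pole at $u=0$. Its residue there is $(1-g)ra-ga=0$, so $\mathbb E\Phi_w\in\mathcal H$ as well. ∎

*Proof of Theorem 3.2.* Use the family (3.2) at the sites of $Y$ and the family $1-\eta_\alpha$ at all other sites. Their product $\Phi$ is admissible. At $w=\sigma$ we have $u=a$, and (3.2) becomes
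$$\Phi_\sigma(1)=0,\qquad \Phi_\sigma(0)=\frac{1+r}{1+ra^2}=\frac1{1-g+ga^2}.$$
Thus the product vanishes at $w=\sigma$ except on the empty configuration. Proposition 3.5(b) now gives (3.1). ∎

## 4. Sieves of dimension $\kappa$

Throughout this section $g$ has dimension $\kappa$, $X$ is the set of primes up to $z$, and $D=z^s$.

### 4.1. Upper bound sieves

Let $\gamma$ be Euler's constant, and put
$$\operatorname{Ein}(t)=\int_0^1\frac{1-e^{-tx}}x\,dx,\qquad I_\kappa(s)=\sup_{\tau>0}\bigl\{\kappa\operatorname{Ein}(2\tau)-s\tau\bigr\}.$$

**Theorem 4.1.** *Fix $s>0$. As $z\to\infty$, uniformly over polynomials $\theta$ of level $z^s$,*
$$\mathbb E|\theta|\ge\bigl(e^{I_\kappa(s)}-o(1)\bigr)V|\theta(\emptyset)| .\tag{4.1}$$
*In particular,*
$$\liminf_{z\to\infty}\frac{m_+}V\ \ge\ e^{I_\kappa(s)}\ \ge\ \Bigl(\frac\kappa e\Bigr)^{\kappa}\Bigl(\frac{2e^\gamma}s\Bigr)^{\kappa}.\tag{4.2}$$

*Proof.* Apply Theorem 3.2 with $\sigma=\tau/\log z$, taking for $Y$ the primes $p\le z$ with $g(p)\le1/2$. This omits a bounded set of primes. The logarithm of the product in (3.1) is at least
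$$\sum_{p\in Y}g(p)\bigl(1-e^{-2\tau x_p}\bigr),$$
which tends to $\kappa\operatorname{Ein}(2\tau)$ by (2.1). Since $D^{-\sigma}=e^{-s\tau}$ and $\tau$ is arbitrary, (4.1) follows.

An upper bound sieve has $L(\theta)=\mathbb E|\theta|$ and $\theta(\emptyset)\ge1$, which gives the first inequality in (4.2). For the second, take $\tau=\kappa/s$ and use
$$\operatorname{Ein}(t)=\log t+\gamma+\int_t^\infty \frac{e^{-x}}x\,dx\ge\log t+\gamma .\qquad∎$$

**Remark 4.2.** (a) For $s\le2$, Selberg's sieve gives $m_+/V\le(1+o(1))\Gamma(\kappa+1)(2e^\gamma/s)^\kappa$; see [1, 8]. This exceeds the right side of (4.2) by the factor $\Gamma(\kappa+1)(e/\kappa)^\kappa$, which is asymptotic to $\sqrt{2\pi\kappa}$.

(b) For an admissible $k$-tuple with singular series $\mathfrak S$, we have $\kappa=k$ and $V\sim\mathfrak S(e^\gamma\log z)^{-k}$. Selberg's main term is $2^kk!\,\mathfrak S(\log D)^{-k}$. By (4.2), no upper bound sieve of level $D$, for any fixed $s$, can replace $2^kk!$ by a constant smaller than $(2k/e)^k$. By Proposition 3.1, there are sequences with vanishing remainders whose unsifted proportion is asymptotically at least this large.

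### 4.2. The sifting limit

The Airy function $\operatorname{Ai}$ is continuous and tends to $0$ at $\pm\infty$. Its modulus attains its maximum only at $a_1'=-1.01879\ldots$, the first zero of $\operatorname{Ai}'$. Put
$$c_0=3^{-1/3}|a_1'|=0.7063\ldots .$$

**Theorem 4.3.** (a) *For every $\kappa>0$, $\ \beta_\kappa\ge2\kappa-2\sqrt{\kappa\log2}$.*

(b) *As $\kappa\to\infty$, $\ \beta_\kappa\ge2\kappa-(c_0+o(1))\kappa^{1/3}$.*

*Together with Selberg's bound (1.1), this gives $\beta_\kappa=2\kappa+O(\kappa^{1/3})$.*

For (b) we construct the realizing process explicitly. Given $\kappa>0$, $\epsilon\in(0,1)$ and $b>0$, define
$$B(y)=2\kappa\int_\epsilon^1\frac{\sin xy}x\,dx,\qquad K(y)=\frac1{(1+iby)^2},$$
$$\Psi(x)=\int_{\mathbb R}e^{-ixy+iB(y)}K(y)\,dy .$$
The function $\Psi$ is the Fourier transform of a nonzero integrable function. It is therefore continuous, vanishes at infinity, and is not identically zero. So there is a least point at which $|\Psi|$ attains its maximum.

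**Proposition 4.4.** *Let $s$ be this point, and suppose that $s>0$. For every $g$ of dimension $\kappa$ and all large $z$, there is a realization $\mu$ of $g$ to level $z^s$ with $\mu(\emptyset)=0$ and $\mu\le2\mathbb P$.*

*Proof.* Let $Q$ be the set of primes in $(z^\epsilon,z]$. As $z\to\infty$, we have $\max_Qr(p)\to0$, and $\sum_Qr(p)$ stays bounded. Let $\Phi$ be the product of the families (3.2), with $\sigma=0$, over $p\in Q$, and of the families $1-\eta_p$ over $p\notin Q$. Define
$$\phi(\eta)=\int_{\mathbb R}e^{-isy}\,\Phi_{iy/\log z}(\eta)\,K(y)\,dy .$$
The substitution $y\to-y$ conjugates the integrand, so $\phi$ is real. By Proposition 3.5(c),
$$\mathbb E[\eta_A\phi]=0\qquad\text{whenever }N(A)\le z^s .\tag{4.3}$$
We claim that for large $z$,
$$\phi(\emptyset)\ne0\qquad\text{and}\qquad|\phi(\eta)|\le|\phi(\emptyset)|\quad\text{for all }\eta.\tag{4.4}$$
Given this, $\mu=(1-\phi/\phi(\emptyset))\,\mathbb P$ has all the required properties by (4.3).

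Clearly $\phi(\eta)=0$ unless $\eta\subset Q$. For $\eta\subset Q$ put $\ell(\eta)=\sum_{p\in\eta}x_p$. At $w=it$, the factor (3.2) equals $-p^{it}$ at an occupied site and $(1+r(p)p^{it})/(1+r(p)p^{-it})$ at an empty one. Hence
$$\phi(\eta)=(-1)^{|\eta|}\int_{\mathbb R}e^{-i(s-\ell(\eta))y+iB_\eta(y)}K(y)\,dy,\tag{4.5}$$
where
$$B_\eta(y)=2\sum_{p\in Q\setminus\eta}\arg\bigl(1+r(p)e^{ix_py}\bigr).$$

We first treat large $\ell(\eta)$. We have
$$|B_\eta'(y)|\le2\sum_{p\in Q}\frac{r(p)}{1-r(p)},$$
which is bounded uniformly in $\eta$, $y$ and large $z$. One integration by parts in (4.5) gives $|\phi(\eta)|\le C/(\ell(\eta)-s)$ for $\ell(\eta)>s$, with $C$ independent of $\eta$ and $z$. Fix $U>s$ so large that
$$|\phi(\eta)|\le\tfrac12|\Psi(s)|\qquad\text{whenever }\ell(\eta)>U .\tag{4.6}$$

If $\ell(\eta)\le U$, then $\eta$ contains at most $U/\epsilon$ primes. Since $\arg(1+re^{i\omega})=r\sin\omega+O(r^2)$, it follows from (2.1) that $B_\eta(y)\to B(y)$ for each $y$, uniformly over these $\eta$. Dominated convergence gives
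$$\phi(\eta)=(-1)^{|\eta|}\Psi(s-\ell(\eta))+o(1),\qquad\text{uniformly for }\ell(\eta)\le U.\tag{4.7}$$

In particular $\phi(\emptyset)\to\Psi(s)\neq0$. Every nonempty $\eta\subset Q$ has $\ell(\eta)>\epsilon$, and the choice of $s$ implies
$$\max_{\epsilon\le\ell\le U}|\Psi(s-\ell)|<|\Psi(s)|.$$
Together with (4.6) and (4.7), this proves (4.4). ∎

*Proof of Theorem 4.3.* (a) Let $\theta$ be a lower bound sieve with $L(\theta)>0$. As $\theta\le0$ away from $\emptyset$, we have $\theta(\emptyset)>0$ and
$$\mathbb E|\theta|=2V\theta(\emptyset)-L(\theta)<2V\theta(\emptyset).$$
By (4.1), no such $\theta$ exists for large $z$ if $I_\kappa(s)>\log2$. Now $\operatorname{Ein}(t)\ge t-t^2/4$, so for $s<2\kappa$,
$$I_\kappa(s)\ge\sup_{\tau>0}\bigl\{(2\kappa-s)\tau-\kappa\tau^2\bigr\}=\frac{(2\kappa-s)^2}{4\kappa}.$$
This proves (a).

(b) Fix $\delta>0$, and take $\epsilon=1/\kappa$ and $b=\delta\kappa^{1/3}$. Substituting $y=\kappa^{-1/3}\xi$ in the definition of $\Psi$ gives
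$$\kappa^{1/3}\Psi(2\kappa+\kappa^{1/3}v)=\int_{\mathbb R}e^{-iv\xi}\,e^{i(B(y)-2\kappa y)}\frac{d\xi}{(1+i\delta\xi)^2}.$$
The Taylor expansion of the sine shows that, for fixed $\xi$,
$$B(y)-2\kappa y=-2y-\frac{\kappa(1-\epsilon^3)y^3}9+O(\kappa|y|^5)\longrightarrow-\frac{\xi^3}9\qquad(\kappa\to\infty).$$
By dominated convergence, $\kappa^{1/3}\Psi(2\kappa+\kappa^{1/3}v)$ converges, uniformly in $v\in\mathbb R$, to
$$\int_{\mathbb R}e^{-iv\xi-i\xi^3/9}\frac{d\xi}{(1+i\delta\xi)^2}=2\pi\,3^{1/3}\int_0^\infty\operatorname{Ai}\bigl(3^{1/3}(v+\delta t)\bigr)\,te^{-t}\,dt .$$
Here we used $(1+i\delta\xi)^{-2}=\int_0^\infty te^{-t}e^{-i\delta\xi t}\,dt$ and the Fourier integral for $\operatorname{Ai}$.

Since $\operatorname{Ai}$ is bounded and uniformly continuous, the right side tends uniformly to $2\pi\,3^{1/3}\operatorname{Ai}(3^{1/3}v)$ as $\delta\to0$. The modulus of this last function has its only maximum at $v=-c_0$ and vanishes at infinity.

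Therefore, given $\delta'>0$, we may choose $\delta$ so that for all large $\kappa$ every maximum point of $|\Psi|$ lies within $\delta'\kappa^{1/3}$ of $2\kappa-c_0\kappa^{1/3}$. At the least such point $s$, Propositions 4.4 and 3.1 give $m_-=0$ for all large $z$. Hence $\beta_\kappa\ge s\ge2\kappa-(c_0+\delta')\kappa^{1/3}$. ∎

**Remark 4.5.** (a) The counterexample survives if remainders are also restricted beyond the level $D$. Give the sequence of Proposition 4.4 total mass $D$. Its remainders vanish for $d\le D$. For $d>D$, the bound $0\le\mu\le2\mathbb P$ shows that they are at most $Dg(d)\le dg(d)$ in modulus. So the sequence satisfies the classical condition $|r_d|\le dg(d)$ on the remainders $r_d$ for every squarefree $d$ composed of primes up to $z$, and none of it survives the sifting.

(b) We do not determine $\beta_\kappa$ exactly, nor do we show that $2\kappa-\beta_\kappa$ really has order $\kappa^{1/3}$. In the model with primes of equal size, Brady [2] improved Selberg's sieve by an amount of cube root order. This suggests that the exponent $1/3$ is correct.

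## 5. Weights for prime tuples

Fix distinct integers $h_1,\dots,h_k$, with $k\ge2$. A *weight of level $D$* is a nonnegative function $\nu$ on $\mathbb Z$ which is a real linear combination of indicator functions of residue classes with moduli at most $D$. This includes every nonnegative divisor sum
$$\nu(n)=\sum_{d_1\mid n+h_1,\ \dots,\ d_k\mid n+h_k}\lambda_{d_1,\dots,d_k}$$
with coefficients supported on $d_1\cdots d_k\le D$.

Write $\langle\cdot\rangle$ for the mean value of a periodic function on $\mathbb Z$. Let $\rho(n)$ be the number of $i$ for which $n+h_i$ has no prime factor up to $D$.

**Theorem 5.1.** *For all sufficiently large $D$, depending only on $h_1,\dots,h_k$, every weight $\nu$ of level $D$ satisfies*
$$\langle\nu\rho\rangle\le10^5\lceil\log_2k\rceil\,\langle\nu\rangle .$$

**Remark 5.2.** (a) The method of Goldston, Pintz and Yıldırım [7], as developed in [11, 13], takes $D=x^\vartheta$ and compares two sums over $x<n\le2x$. The main term of $\sum\nu(n)$ is $x\langle\nu\rangle$. The main term of $\sum\nu(n)\,\#\{i:n+h_i\text{ is prime}\}$ is
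$$\frac{x}{\log x}\,\langle\nu\rho\rangle\prod_{p\le D}\Bigl(1-\frac1p\Bigr)^{-1}\sim e^\gamma\vartheta\,x\,\langle\nu\rho\rangle .$$
The number of primes detected is governed by the ratio of these main terms. The weights of [11] make the ratio $(\vartheta/2+o(1))\log k$, and Theorem 5.1 shows that it is $O(\log k)$ for every weight. Thus, even under the Elliott–Halberstam conjecture, this method needs $k\ge e^{cm}$ shifts to detect $m$ primes, with an absolute $c>0$.

(b) We have not optimized the constant. The theorem does not cover weights which are nonnegative only on $[x,2x]$, or arguments that use further information about the primes.

We first reduce to the setting of Section 2. Put $J=\lceil\log_2k\rceil$ and $t_j=2^{j-J}$ for $0\le j\le J$, so that $t_0\le1/k$ and $t_J=1$. Let $Q$ be the set of primes in $(D^{t_0},D]$. The sites are the pairs $(p,i)$ with $p\in Q$ and $1\le i\le k$, each with norm $p$ and density $1/p$.

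An integer $n$ determines the configuration $\eta_{(p,i)}=\mathbf 1_{p\mid n+h_i}$. For large $D$, the configurations arising in this way are exactly the *simple* ones, in which each $p$ occupies at most one site. Below, $\langle\cdot\rangle$ refers to this law and $\mathbb E$ to the product law. All $o(1)$ terms refer to $D\to\infty$ and are uniform in $\nu$.

**Lemma 5.3.** *Let $\nu$ be a weight of level $D$ with $\langle\nu\rangle=1$. There is a polynomial $\theta$ of level $D$, nonnegative on simple configurations, such that for every function $F$ of $\eta$,*
$$\langle\nu F\rangle=\langle\theta F\rangle=\mathbb E[\theta F]+o(1)\sup|F| .$$

*Proof.* Let $\theta$ be the conditional expectation of $\nu$ given $\eta$. The indicator of a residue class modulo $q$ is a product of independent factors, one for each prime $p\mid q$. If $p\notin Q$, the conditional expectation of the factor is constant. If $p\in Q$, it is a function of the vector $(\eta_{(p,i)})_i$. This vector is zero or a unit vector, so the function may be taken affine. Hence $\theta=\sum\lambda_A\eta_A$, the sum being over simple $A$ with $N(A)\le D$. This formula defines $\theta$ on all configurations.

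Since $\sum_Q1/p=O_k(1)$, each simple configuration $A'$ occurs for a proportion at least $c_k/N(A')$ of the integers, where $c_k>0$. Möbius inversion gives $|\lambda_A|\le\sum_{A'\subset A}\theta(A')$. Therefore
$$\sum_A\frac{|\lambda_A|}{N(A)}\le\prod_{p\in Q}\Bigl(1+\frac kp\Bigr)\sum_{A'\text{ simple}}\frac{\theta(A')}{N(A')}=O_k(1).\tag{5.1}$$

For simple $A$, the event $\{\eta_A=1\}$ has probability $1/N(A)$ under both laws. Conditionally on this event, the two laws differ in total variation by
$$O_k\Bigl(\sum_{p\mid N(A)}\frac1p+\sum_{p\in Q}\frac1{p^2}\Bigr)=O_k(D^{-t_0}),$$
because $N(A)\le D$ has at most $1/t_0$ prime factors. Summing over $A$ and using (5.1) completes the proof. ∎

*Proof of Theorem 5.1.* We may assume that $\langle\nu\rangle=1$. Fix a coordinate $i$, which we omit from the notation for the moment. Let $R_j$ be the indicator that no site $(p,i)$ with $p\le D^{t_j}$ is occupied, so that $R_0=1$. Define
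$$M_j=\frac{t_0R_j}{\mathbb ER_j},\qquad\Delta_j=\frac{M_{j+1}-M_j}{t_j}.$$
Mertens' theorem gives $M_j=(1+o(1))t_jR_j$. So for large $D$,
$$t_jR_j\le2M_j,\qquad|\Delta_j|\le2R_j .\tag{5.2}$$
Moreover, $\Delta_j$ has mean zero with respect to the sites with $D^{t_j}<p\le D^{t_{j+1}}$, whatever the state of the other sites. Hence
$$\mathbb E[\eta_A\Delta_j]=0\qquad\text{unless }N(A)>D^{t_j}.\tag{5.3}$$

We use the two functions
$$\psi(w)=\frac{2(\cosh w-1)}w,\qquad\chi(w)=\frac w{(1+w)^2}.$$
Both equal $w+O(w^2)$ near $0$. Both $\chi$ and $e^{-w}\psi(w)=(1-e^{-w})^2/w$ belong to $\mathcal H$. With $q(y)=|y|/(1+y^2)$, we have for real $y$
$$\operatorname{Re}\psi(iy)=0,\quad|\psi(iy)|\le5q(y),\quad|\chi(iy)|=q(y),\quad\operatorname{Re}\chi(iy)=2q(y)^2 .\tag{5.4}$$
The second bound follows from $|\psi(iy)|\le\min(|y|,4/|y|)$.

Let $\delta=10^{-4}/J$. For $1\le l\le J$, define a family on the sites of coordinate $i$ by
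$$\Phi^{(i)}_w=1+\sum_{j<l}\Bigl[\delta\,\Delta_j\,\psi(wt_j\log D)-2500\,\delta^2R_j\,\chi(wt_j\log D)\Bigr].$$
We check that it is admissible. Condition 2 of Definition 3.4 follows from (5.3) and the properties of $\psi$ and $\chi$.

For condition 1, take $w=it$ and put $q_j=q(tt_j\log D)$. Let $q_*$ be the largest $q_j$ among those $j<l$ with $R_j=1$. We have $q(y)\le\min(|y|,1/|y|)\le2q(y)$, and the $t_j$ are dyadic. Summing two geometric series therefore gives $\sum_{j<l}R_jq_j\le8q_*$. By (5.2) and (5.4),
$$|\Phi^{(i)}_{it}-1|\le(80\delta+20000\delta^2)q_*\le82\,\delta q_*,\qquad \operatorname{Re}\bigl(\Phi^{(i)}_{it}-1\bigr)\le-5000\,\delta^2q_*^2 .$$
Hence $|\Phi^{(i)}_{it}|^2\le1-10000\,\delta^2q_*^2+82^2\delta^2q_*^2\le1$, as required.

By Proposition 3.5(a), $\Phi=\prod_i\Phi^{(i)}$ is admissible. For $0<\tau\le1$ and $\sigma=\tau/\log D$, the function $\Phi_\sigma$ is real and is $O_k(1)$. Apply Lemma 5.3, then Proposition 3.5(b), then Lemma 5.3 again, to obtain
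$$\langle\nu\Phi_\sigma\rangle\le e^{\tau}\sup_t|\langle\nu\Phi_{it}\rangle|+o(1)\le e^\tau+o(1).\tag{5.5}$$
The last step uses $\nu\ge0$. On the other hand, the sum $\sum_{j<l}t_j\Delta_j$ telescopes, so
$$\Phi_\sigma=1+\tau\sum_{i=1}^k\Bigl[\delta\bigl(M^{(i)}_l-M^{(i)}_0\bigr)-2500\,\delta^2\sum_{j<l}t_jR^{(i)}_j\Bigr]+O_k(\tau^2).$$

Put $S_j=\sum_i\langle\nu M_j^{(i)}\rangle$, so that $S_0=kt_0\le1$. Insert the last expansion in (5.5) and use (5.2). Choosing $\tau$ small in terms of $k$, and then $D$ large, we find that
$$\delta(S_l-S_0)-5000\,\delta^2\sum_{j<l}S_j\le2\qquad(1\le l\le J).$$
Let $S=\max_jS_j$. If the maximum is attained at $j=0$, then $S\le1$. Otherwise, take for $l$ an index at which it is attained. Since $5000\,\delta J=1/2$, we obtain $\delta(S-1)-\delta S/2\le2$. In both cases $S\le2+4\cdot10^4J$.

Finally, $\rho\le\sum_iR^{(i)}_J\le2\sum_iM_J^{(i)}$. Hence $\langle\nu\rho\rangle\le2S\le10^5J$. ∎
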